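\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\sE}{\mathcal E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pr}{\operatorname{pr}}

\title[Multiplier fields and Kummer rigidity]{Homoclinic orbits, multiplier fields and Kummer rigidity for surface automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Milnor conjectured that a rational map with integer multipliers is a power map, a Chebyshev map or a Latt\`es map. This was proved by Ji and Xie, and extended to number fields by Huguin. We prove the corresponding statement for automorphisms of complex projective surfaces: if the entropy is positive and the multipliers of the saddle cycles lie in a finitely generated field, then the automorphism is a Kummer example.

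The proof combines periodic orbits shadowing homoclinic loops, Baker's theorem, and a two-dimensional Poincar\'e map obtained by a Hartogs type argument.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Kummer examples}
Let $X$ be a smooth complex projective surface and let $f$ be an automorphism of $X$ with entropy $\log d>0$. Denote by $\mu_f$ its measure of maximal entropy. The pair $(X,f)$ is a \emph{Kummer example} if there are a birational morphism $\pi:X\to X_0$ onto an orbifold, a finite orbifold cover $\epsilon:Y\to X_0$ by a complex torus, and automorphisms $f_0$ of $X_0$ and $\hat f$ of $Y$ with $\pi\circ f=f_0\circ\pi$ and $\epsilon\circ\hat f=f_0\circ\epsilon$. These are the counterparts of Latt\`es maps, and they satisfy an analogue of Zdunik's theorem.

\begin{thm}[Cantat--Dupont \cite{CDup}]\label{CD}
The pair $(X,f)$ is a Kummer example if and only if $\mu_f$ is not singular with respect to Lebesgue measure.
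\end{thm}

Filip and Tosatti \cite{FT} gave another proof for K3 surfaces, which covers the non-projective ones.

\subsection{Milnor's conjecture for surface automorphisms}
Milnor \cite{Mi} conjectured that exceptional endomorphisms of $\mathbb P^1$ can be recognized from the arithmetic of their multipliers. Ji and Xie \cite{JX} proved that a map whose multipliers are integers of a fixed imaginary quadratic field is exceptional (see also \cite{BGHR}). Huguin \cite{Hu} allowed an arbitrary number field. Refinements are given in \cite{JXZ,ML}; the latter paper also discusses polynomial skew products and the work of Y.~Zhang on them.

For invertible maps, the closest earlier result we know is due to Cantat and Dujardin \cite{CDuj}. They showed that the unstable multipliers of a loxodromic automorphism of $\C^2$ do not lie in a number field, under one of two extra hypotheses. Either the map is hyperbolic and has two saddles with different Lyapunov exponents, or some saddle has a larger exponent than the measure of maximal entropy.

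We settle the problem for automorphisms of projective surfaces, with no extra hypothesis. A cycle of period $n$ is a \emph{saddle} if $Df^n$ has eigenvalues $\la^s,\la^u$ with $|\la^s|<1<|\la^u|$ along it. These are its \emph{multipliers}.

\begin{thm}\label{main}
Let $f$ be an automorphism of positive entropy of a complex projective surface $X$. The following are equivalent.
\begin{enumerate}
\item[(i)] $(X,f)$ is a Kummer example.
\item[(ii)] Some number field contains the multipliers of all but finitely many saddle cycles.
\item[(iii)] There is an open set $\Omega$ meeting $\supp\mu_f$ such that some finitely generated subfield of $\C$ contains the multipliers of all saddle cycles that meet $\Omega$.
\end{enumerate}
\end{thm}

\begin{cor}\label{K3}
Assume that $(X,f)$ is not a Kummer example and that $f$ multiplies a nonzero meromorphic pluricanonical form by a constant. Then the field generated by the unstable multipliers is not finitely generated. This holds for every automorphism of positive entropy of a projective K3 surface of Picard number at most $16$.
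\end{cor}

\subsection{A criterion via homoclinic orbits}
To a transverse homoclinic orbit of a saddle fixed point $p$ we attach two complex numbers. We call $p$ \emph{linear} if, when two homoclinic loops are joined by a long stay near $p$, these numbers do not depend on the length of the stay. See Definition \ref{deflinear}. The following criterion plays the role of the exceptional criterion of \cite[Section 2]{JX}.

\begin{thm}\label{criterion}
Let $p$ be a saddle fixed point whose transverse homoclinic points accumulate at every point of $\supp\mu_f$. If $p$ is linear, then $(X,f)$ is a Kummer example.
\end{thm}

\subsubsection{Strategy of the proof}
The guiding idea is that of Ji and Xie, which builds on work of Ritt \cite{Ri} and Eremenko--van Strien \cite{EvS}. The multipliers of the cycles shadowing a homoclinic orbit determine a transition map. Arithmetic forces this map to be affine, and then the Poincar\'e map is periodic. The asymptotics of such multipliers in dimension two were studied in \cite{CDuj}.

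Three new points arise. First, the multipliers of an automorphism are units, so Baker's theorem turns exponential closeness into equality. This shows that (iii) produces a linear saddle.

Second, a saddle has no Poincar\'e map a priori, and need not even be formally linearizable. We show that a linear saddle is formally linearizable, in coordinates which straighten \emph{one} of the two invariant laminations. The obstructions that appear are related to the Anosov cocycle \cite{HK} and to the templates of \cite{TZ}. Since a horseshoe has non-polar slices, the linearization converges and extends to a meromorphic map $\C^2\dashrightarrow X$.

Third, the other lamination is straightened by a global argument with the Green currents, in the spirit of Lelong's work on orders of growth \cite{Le}. The Poincar\'e map then has a group of periods of rank $2$, $3$ or $4$, and the cohomology of $X$ excludes the first two values.

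\subsubsection{Further discussion}
Our argument uses the multipliers themselves. It does not answer the following question.

\begin{que}
Is $(X,f)$ a Kummer example as soon as the traces and determinants of $Df^n$ at saddle cycles lie in a number field, or as soon as all saddle cycles have the same Lyapunov exponents?
\end{que}

\subsection{Organization of the paper}
Section \ref{sechomo} introduces the homoclinic invariants and computes their asymptotics. Section \ref{secpoincare} constructs the Poincar\'e map of a linear saddle. Theorem \ref{criterion} is proved in Section \ref{seckummer}. Theorem \ref{main} and Corollary \ref{K3} are proved in Section \ref{secmain}.

\section{Homoclinic orbits and their invariants}\label{sechomo}
Throughout Sections \ref{sechomo}--\ref{seckummer}, $p$ is a saddle fixed point with multipliers $\la,\si$, where $|\si|<1<|\la|$. Set $L(x,y):=(\la x,\si y)$ and $\theta:=\max(|\la|^{-1},|\si|)$. We write $\D(r)$ for the disk $\{|z|<r\}$ and $\D:=\D(1)$. The invariant manifolds of $p$ are parametrized by injective immersions $\psi^u,\psi^s:\C\to X$ with
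$$\psi^u(0)=\psi^s(0)=p,\qquad f\psi^u(x)=\psi^u(\la x),\qquad f\psi^s(y)=\psi^s(\si y).$$
We refer to \cite{KH} for the standard facts on hyperbolic sets, and to \cite{Ra} for potential theory.

\subsection{Charts along the invariant manifolds}
The group $\{(j,k)\in\Z^2:\la^j\si^k=1\}$ is either trivial or generated by a pair $(a,b)$ of positive integers. In the second case set $w:=x^ay^b$. In the first case all series in $w$ below are zero, and all conditions on multiples of $a$ or $b$ are empty.

A \emph{chart} is a system of holomorphic coordinates, defined near the cross $\{xy=0,\ |x|,|y|\le1\}$, in which $\psi^u(x)=(x,0)$, $\psi^s(y)=(0,y)$ and
$$f(x,y)=(\la xe^{F},\si ye^{G}),\qquad F,G\text{ divisible by }xy.$$

\begin{lem}\label{normalform}
After rescaling $\psi^u$ and $\psi^s$, there are $\hat F,\hat G\in w\C[[w]]$ and a sequence of charts with the following properties. In the $N$-th chart, $F\equiv\hat F$ and $G\equiv\hat G$ modulo $(xy)^N$. The coordinates of the next chart differ from those of the $N$-th by factors $\exp O((xy)^N)$.
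\end{lem}
\begin{proof}
Start with coordinates whose axes are parametrized by $\psi^u,\psi^s$. Then $f$ has the above form, with only $F(x,0)=G(0,y)=0$. Replacing $x$ by $xe^g$ replaces $F$ by $F+g\circ f-g$, and similarly for $y$ and $G$.

At step $N\ge0$, consider the monomials $x^jy^k$ of $F$ with $\min(j,k)=N$ and $\la^j\si^k\ne1$. Divide each by $1-\la^j\si^k$ and let $g$ be their sum. These divisors are bounded away from $0$, and grow like $|\la|^j$ when $k=N$. So $g$ is holomorphic near the cross. Treat $G$ in the same way. Step $0$ makes $F,G$ divisible by $xy$. For $N\geq1$ we have $g\circ f\equiv g\circ L$ modulo $(xy)^{N+1}$, so step $N$ removes the chosen monomials.
\end{proof}

\subsection{Homoclinic invariants}
In a chart, the form $dx$ along $\{x=0\}$ satisfies $f^*dx=\la\,dx$. It therefore extends to a nonvanishing conormal field $\vartheta^s$ along $\psi^s$ with $f^*\vartheta^s=\la\vartheta^s$. Likewise $dy$ extends to a conormal field $\vartheta^u$ along $\psi^u$ with $f^*\vartheta^u=\si\vartheta^u$.

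By a \emph{homoclinic point} we mean a transverse intersection $z=\psi^u(\xi)=\psi^s(\eta)$ different from $p$. Let $\sE^u,\sE^s\subset\C^*$ be the sets of these parameters $\xi,\eta$. The nonzero numbers
$$c^u(z):=\vartheta^s\big((\psi^u)'(\xi)\big),\qquad c^s(z):=\vartheta^u\big((\psi^s)'(\eta)\big)$$
depend only on the orbit of $z$. We recenter the two parametrizations at $z$ by setting
$$U_\eta(s):=\psi^u\big(\xi+s/c^u(z)\big),\qquad S_\xi(t):=\psi^s\big(\eta+t/c^s(z)\big).$$
Then $fU_\eta(s)=U_{\si\eta}(\la s)$ and $fS_\xi(t)=S_{\la\xi}(\si t)$.

Now take any $\eta\in\sE^s$ and $\xi\in\sE^u$, not necessarily attached to the same point. As $n\to\infty$, $U_{\si^n\eta}$ converges locally uniformly to $\psi^u$. So for large $n$ there is a unique $(s,t)$ near $(\xi,0)$ with $U_{\si^n\eta}(s)=S_\xi(t)$. This intersection is a homoclinic point, denoted by $z_n(\eta,\xi)$.

\begin{defi}\label{deflinear}
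The saddle $p$ is \emph{linear} if it has a homoclinic point and if, for all $\eta\in\sE^s$ and $\xi\in\sE^u$, the sequences $c^u(z_n(\eta,\xi))$ and $c^s(z_n(\eta,\xi))$ are eventually constant.
\end{defi}

This notion is unchanged when $f$ is replaced by $f^{-1}$, which exchanges $c^u$ and $c^s$.

\subsection{Asymptotics along two loops}
Fix a chart and let $|\eta|,|\xi|<1$. Near its base point, $U_\eta$ is a graph $y=\eta+\varphi_\eta(x)$, with tangent vector
$$U_\eta'=e^{A_\eta(x)}(1,\varphi_\eta'(x)).$$
Similarly $S_\xi$ is a graph $x=\xi+\gamma_\xi(y)$, along which
$$\vartheta^s/c^u(\psi^u(\xi))=e^{B_\xi(y)}(dx-\gamma_\xi'(y)\,dy).$$
The four germs $\varphi_\eta,A_\eta,\gamma_\xi,B_\xi$ vanish at $0$. Define a germ $H=H_{\eta,\xi}$ by
\begin{equation}\label{H}
H(u,v):=A_\eta(\mathsf x)+B_\xi(\mathsf y)+\log\big(1-uv\,\varphi_\eta'(\mathsf x)\gamma_\xi'(\mathsf y)\big),
\end{equation}
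where $\mathsf x,\mathsf y$ are the functions of $(u,v)$ determined by
$$\mathsf x=u(\xi+\gamma_\xi(\mathsf y)),\qquad \mathsf y=v(\eta+\varphi_\eta(\mathsf x)).$$

For large $n$ and $(x_n,y_0)\in\D^2$, there is a unique orbit segment $(x_i,y_i)_{0\le i\le n}$ near the cross with these boundary values. It is holomorphic in $(x_n,y_0)$ and satisfies $|x_iy_i|=O(\theta^n)$. Indeed, it is obtained by applying the contraction principle to
$$x_i=\la^{i-n}x_n\exp\Big(-\sum_{i\le j<n}F(x_j,y_j)\Big),\qquad y_i=\si^iy_0\exp\Big(\sum_{j<i}G(x_j,y_j)\Big).$$
Let $F_n$ and $G_n$ be the sums of $F$ and $G$ over $0\le j<n$, viewed as functions of $(x_n,y_0)$. Let $\ep_n=O(n\theta^n)$ be the supremum of $|F_n|+|G_n|$ on $\D^2$.

\begin{lem}\label{asymptotic}
If $p$ is linear, then
$$H(\la^{-n},\si^n)+(F_n+x\,\partial_xF_n)(\xi,\eta)=O(\theta^n\ep_n+\ep_n^2).$$
\end{lem}
\begin{proof}
Let $C_n$ be $c^u(z_n(\eta,\xi))$ divided by $c^u(\psi^s(\eta))\,c^u(\psi^u(\xi))$. Consider the orbit segments starting on $U_\eta$, parametrized by $x_n$. By the definitions,
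$$C_n=e^{A_\eta(x_0)+B_\xi(y_n)}\,\la^{-n}\frac{dx_n}{dx_0}\Big(1-\gamma_\xi'(y_n)\frac{dy_n}{dx_n}\Big),$$
evaluated at the segment that ends on $S_\xi$. We have $x_0=\la^{-n}x_ne^{-F_n}$ and $y_n=\si^ny_0e^{G_n}$. If $F_n=G_n=0$, the formula reads $\log C_n=H(\la^{-n},\si^n)$.

In general, Cauchy's estimates show that $F_n$ and $G_n$ change $x_0$, $y_n$ and $dy_n/dx_n$ by $O(\theta^n\ep_n)$. Moreover $(x_n,y_0)=(\xi,\eta)+O(\theta^n)$ and $dy_0/dx_n=O(\theta^n)$, so
$$\log\Big(\la^{-n}\frac{dx_n}{dx_0}\Big)=(F_n+x\,\partial_xF_n)(\xi,\eta)+O(\theta^n\ep_n+\ep_n^2).$$
Thus $\log C_n$ equals the left side of the asserted formula up to the stated error. In particular $C_n\to1$. By linearity, $C_n=1$ for large $n$.
\end{proof}

\subsection{Horseshoes}
\begin{lem}\label{horseshoe}
Assume that $p$ has a homoclinic point, and let $0<\ep<1$ and $\delta>0$. There are $c>0$ and a non-polar compact set $K\subset\D(|\si|)$, in which $\sE^s\cap K$ is dense, such that
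$$\operatorname{diam}f^{-n}U_\eta\big(\D(c|\la|^{(1-\ep)n})\big)<\delta\qquad(\eta\in\sE^s\cap K,\ n\ge0).$$
In particular, the family $(U_\eta)_{\eta\in\sE^s\cap K}$ is normal on $\C$.
\end{lem}
\begin{proof}
By the Smale--Birkhoff theorem, the orbits that follow a given homoclinic loop, with at least $\ell$ steps near $p$ between two loops, form a horseshoe $\Lambda$. For $\ell$ large, $Df^{-n}$ has norm $O(|\la|^{-(1-\ep)n})$ on the unstable bundle of $\Lambda$.

Let $K$ parametrize the intersection of $\Lambda$ with a small local stable manifold of $p$. Homoclinic points are dense in it. It has positive Hausdorff dimension, so it is non-polar.

The map $f^{-n}U_\eta$ is an injective parametrization of the unstable manifold of a point of $\Lambda$, and its derivative at $0$ is $O(|\la|^{-(1-\ep)n})$. By Koebe's one-quarter theorem, it sends the stated disk into a local unstable manifold of small uniform size. Normality follows from Montel's theorem.
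\end{proof}

\section{The Poincar\'e map of a linear saddle}\label{secpoincare}
\begin{thm}\label{poincare}
Let $p$ be a linear saddle. After possibly replacing $f$ by $f^{-1}$, there is a meromorphic map $\Phi:\C^2\dashrightarrow X$ such that
\begin{enumerate}
\item[(i)] $f\circ\Phi=\Phi\circ L$, and $\Phi(x,0)=\psi^u(x)$, $\Phi(0,y)=\psi^s(y)$;
\item[(ii)] $\Phi$ is a local biholomorphism at each point of the two axes;
\item[(iii)] $\Phi(x,\eta)=U_\eta(x)$ for every $\eta\in\sE^s$.
\end{enumerate}
\end{thm}

We assume in this section that $p$ is linear. Until Section \ref{convergence}, the parameters $\eta\in\sE^s$ and $\xi\in\sE^u$ have modulus less than $1$. We use the following elementary fact, proved by looking at the poles of the generating series.

\medskip
$(\ast)$ \emph{If the $\rho_i$ are distinct with $|\rho_i|>r$, the $P_i$ are polynomials, and the finite sum $\sum_iP_i(n)\rho_i^n$ is $O(r^n)$, then every $P_i$ is zero.}

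\subsection{Formal linearization}
\begin{lem}
In Lemma \ref{normalform}, $\hat F=\hat G=0$.
\end{lem}
\begin{proof}
Otherwise, let $k$ be the smaller of their orders in $w$. Exchanging $f$ and $f^{-1}$ if necessary, we have $\hat F=\alpha w^k+\cdots$ with $\alpha\ne0$. Use the $N$-th chart, where $\theta^N<|\la|^{-ka}$.

Along an orbit segment, $w=\la^{-an}x_n^ay_0^b(1+O(n\theta^n))$. So $\ep_n=O(n|\la|^{-kan})$, and for some $r<|\la|^{-ka}$,
$$F_n(x,y)=n\alpha\la^{-kan}(x^ay^b)^k+O(r^n).$$
After increasing $r$ within this range, Lemma \ref{asymptotic} gives
$$H(\la^{-n},\si^n)+n\alpha(1+ka)(\xi^a\eta^b)^k\la^{-kan}=O(r^n).$$
Up to $O(r^n)$, the first term is a finite sum of exponentials with constant coefficients. This contradicts $(\ast)$.
\end{proof}

The charts of Lemma \ref{normalform} thus converge, in the $(xy)$-adic sense, to a \emph{formal chart} in which $f=L$. The Taylor coefficients of $\varphi_\eta,A_\eta,\gamma_\xi,B_\xi$ stabilize, and from now on these symbols denote the limiting formal series. We are free to make the substitutions
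\begin{equation}\label{subst}
(x,y)\mapsto(xe^{g_1(w)},ye^{g_2(w)}),\qquad g_1,g_2\in w\C[[w]],
\end{equation}
since they commute with $L$ and their truncations are changes of chart.

Let $\mathcal R$ be the ring of formal sums $\sum c_\rho[\rho]$, where $\rho$ runs over the monoid generated by $\la^{-1}$ and $\si$, and $[\rho][\rho']=[\rho\rho']$. In the $N$-th chart, $\ep_n=O(n\theta^{Nn})$. Applying Lemma \ref{asymptotic} and $(\ast)$ for every $N$, we obtain
\begin{equation}\label{identity}
H_{\eta,\xi}([\la^{-1}],[\si])=0\quad\text{in }\mathcal R,\qquad\text{for all }\eta,\xi.
\end{equation}

\subsection{One lamination is straight}
\begin{pro}\label{straight}
After possibly replacing $f$ by $f^{-1}$, the formal chart can be chosen so that $U_\eta(s)=(s,\eta)$ for all $\eta$.
\end{pro}
\begin{proof}
We first normalize the chart. Fix $\eta_0$ and $\xi_0$. The substitution \eqref{subst} with $g_i=c_iw^m$ changes $\varphi_{\eta_0}$ by $c_2\eta_0^{mb+1}x^{ma}$ and $\gamma_{\xi_0}$ by $c_1\xi_0^{ma+1}y^{mb}$, up to terms of higher order. By induction on $m$ we may assume:
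\begin{enumerate}
\item[(N1)] $\varphi_{\eta_0}$ has no term of degree divisible by $a$, and $\gamma_{\xi_0}$ has no term of degree divisible by $b$.
\end{enumerate}
For $g\in w\C[[w]]$, set
$$\tilde A_\eta(x):=A_\eta(x)-g\big(x^a(\eta+\varphi_\eta(x))^b\big),\qquad
\tilde B_\xi(y):=B_\xi(y)+g\big((\xi+\gamma_\xi(y))^ay^b\big).$$
Since $[\la^{-a}]=[\si^b]$, the two corrections cancel in \eqref{identity}. So \eqref{identity} remains true with $\tilde A,\tilde B$ in place of $A,B$. By induction on the degree we choose $g$ so that:
\begin{enumerate}
\item[(N2)] $\tilde A_{\eta_0}$ has no term of degree divisible by $a$.
\end{enumerate}

We claim that all the $\tilde A_\eta$ and $\tilde B_\xi$ vanish, and that either all the $\varphi_\eta$ or all the $\gamma_\xi$ vanish. Let $j,k,j',k'$ be the smallest orders of $\tilde A_\eta,\tilde B_\xi,\varphi_\eta,\gamma_\xi$ as the parameters vary. Denote the corresponding coefficients by $\tilde A_j(\eta)$, $\tilde B_k(\xi)$, $\varphi_{j'}(\eta)$, $\gamma_{k'}(\xi)$. The three summands of \eqref{H} have the leading terms
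$$\tilde A_j(\eta)\xi^j\,[\la^{-j}],\qquad \tilde B_k(\xi)\eta^k\,[\si^k],\qquad -P(\eta)Q(\xi)\,[\la^{-j'}\si^{k'}],$$
where $P(\eta):=j'k'\varphi_{j'}(\eta)\eta^{k'-1}$ and $Q(\xi):=\gamma_{k'}(\xi)\xi^{j'-1}$. All other terms of a summand involve symbols $[\rho]$ of smaller modulus. A leading term is absent if an order occurring in it is infinite. Otherwise its coefficient is a nonzero function of $(\eta,\xi)$.

The claim says that all three leading terms are absent. If not, choose one whose symbol $[\rho]$ has maximal modulus. By \eqref{identity}, the leading terms with symbol $[\rho]$ add up to zero, so there are at least two of them.

Suppose that they are exactly the first two. Then $\la^j\si^k=1$, so $a$ divides $j$, and $\tilde A_j(\eta_0)=0$ by (N2). Taking $\eta=\eta_0$ gives $\tilde B_k\equiv0$, a contradiction.

So the third term is among them, and $P(\eta)Q(\xi)$ equals $\tilde A_j(\eta)\xi^j$, or $\tilde B_k(\xi)\eta^k$, or their sum. It follows that one of two things happens:
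\begin{itemize}
\item $\rho=\la^{-j}$ and $Q$ is a nonzero multiple of $\xi^j$;
\item $\rho=\si^k$ and $P$ is a nonzero multiple of $\eta^k$.
\end{itemize}
(In the case of the sum, reduce functions of $\eta$ modulo $\C\eta^k$ and functions of $\xi$ modulo $\C\xi^j$; then $P\otimes Q$ becomes zero.) In the first case $\la^{j-j'}\si^{k'}=1$, so $b$ divides $k'$, while $\gamma_{k'}(\xi_0)\ne0$. In the second case $a$ divides $j'$, while $\varphi_{j'}(\eta_0)\ne0$. Both contradict (N1), and the claim is proved.

Condition (N1) is symmetric, so the claim also holds for $f^{-1}$ in the same chart with the coordinates exchanged. Replacing $f$ by $f^{-1}$ if necessary, we may assume that all $\varphi_\eta$ vanish and that $A_\eta(x)=g(x^a\eta^b)$. The parameter of $U_\eta$ is then
$$s=\int_0^xe^{-g(t^a\eta^b)}\,dt=xe^{g_1(x^a\eta^b)},$$
with $g_1$ independent of $\eta$. The substitution \eqref{subst} with this $g_1$ and $g_2=0$ finishes the proof.
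\end{proof}

\subsection{Convergence and continuation}\label{convergence}
We use the following theorem of Rothstein \cite{Ro}, in the form obtained by combining it with Levi's theorem on the radius of meromorphy; see \cite{Siu,JP}.

\begin{thm}\label{rothstein}
Let $g$ be holomorphic on $\D(r)\times\D(r')$, and let $K\subset\D(r')$ be compact and non-polar. If $g(\cdot,y)$ extends meromorphically to $\C$ for every $y\in K$, then $g$ extends meromorphically to $\C\times\D(r')$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{poincare}]
Express the inverse of the formal chart of Proposition \ref{straight} in a fixed holomorphic chart. Along the vertical axis it is a formal series $\Phi=\sum_{j\ge0}\Phi_j(y)x^j$, with $\Phi_j$ holomorphic near $\overline\D$ and $\Phi_0(y)=(0,y)$. It satisfies
$$\Phi(x,y)=f^{-1}\Phi(\la x,\si y),\qquad \Phi(x,\eta)=U_\eta(x).$$
Write $\|\cdot\|_r$ for the supremum on $\D(r)$. Choose $\delta,C>0$ such that, in the chart, $f^{-1}$ is holomorphic and bounded by $C$ on the closed $\delta$-neighborhood of $\{0\}\times\overline{\D(|\si|)}$. Let $K$ be given by Lemma \ref{horseshoe}. By the case $n=0$ of that lemma, after enlarging $C$ there is $r_0>0$ with $|\Phi_j|\le Cr_0^{-j}$ on $K$ for all $j$.

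Define $r_N>0$ by $\sum_{j=1}^N\|\Phi_j\|_{|\si|}\,r_N^j=\delta$, and let $\Phi^{(N)}$ be the truncation of $\Phi$ at order $N$. The map $f^{-1}\Phi^{(N)}(\la x,\si y)$ is bounded by $C$ on $\D(r_N/|\la|)\times\D$, and agrees with $\Phi$ up to order $N$. Hence $\|\Phi_j\|_1\le C(|\la|/r_N)^j$ for $j\le N$. Since $K$ is non-polar, the two-constants theorem gives $\omega\in(0,1)$, independent of $j$ and $N$, with
$$\|\Phi_j\|_{|\si|}\le C\big(r_0^{\omega}(r_N/|\la|)^{1-\omega}\big)^{-j}\qquad(j\le N).$$
Fix $\kappa\in(0,1)$ with $C\kappa/(1-\kappa)\le\delta$. By the definition of $r_N$,
$$r_N\ge\kappa\,r_0^\omega(r_N/|\la|)^{1-\omega}.$$
So $r_N$ is bounded below independently of $N$, and $\Phi$ converges on some $\D(r)\times\D(|\si|)$.

By the normality in Lemma \ref{horseshoe}, $\Phi(\cdot,y)$ extends to an entire curve for every $y\in K$. Embed $X$ in a projective space and apply Theorem \ref{rothstein} to the affine coordinates of $\Phi$. (We may first shrink the bidisk and replace $K$ by some $\si^mK$, so that these coordinates are holomorphic.) Thus $\Phi$ extends meromorphically to some $\C\times\D(r')$. The formula $\Phi=f^{-n}\circ\Phi\circ L^n$ extends it to $\C^2$. Properties (i)--(iii) hold near the origin, and they propagate by equivariance.
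\end{proof}

\section{A linear saddle implies Kummer}\label{seckummer}
\subsection{Green currents}
We recall some facts from \cite{Ca,DS}; see \cite[Section 2]{CDup}. The only eigenvalues of $f^*$ on $H^2(X,\C)$ off the unit circle are $d$ and $d^{-1}$, and they are simple. There are closed positive $(1,1)$-currents $T^\pm$, with continuous local potentials, such that
$$f^*T^\pm=d^{\pm1}T^\pm,\qquad \mu_f=T^+\wedge T^-.$$
Their classes $\Theta^\pm$ are nef classes in $\mathrm{NS}(X)_\R$ with $\Theta^+\cdot\Theta^-=1$. The measure $\mu_f$ is mixing, non-atomic and hyperbolic.

\begin{lem}\label{finitemass}
There is a proper algebraic subset $E\subset X$ with the following property. If $\phi:\C^*\to X$ is holomorphic, $\phi(\C^*)\not\subset E$, and $\phi^*(T^++T^-)$ has finite mass, then $\phi$ extends to $\mathbb P^1$.
\end{lem}
\begin{proof}
The class $\Theta^++\Theta^-$ is big. So it is the sum of the class of a K\"ahler form $\omega$ and that of an effective $\R$-divisor $D$. Let $E$ be the support of $D$. By the Poincar\'e--Lelong formula,
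$$T^++T^-=\omega+[D]+dd^cg,$$
with $g$ bounded below. Let $A(t)$ be the $\omega$-area of $\phi$ on $\{e^{-t}<|\zeta|<e^t\}$. Jensen's formula gives $\int_0^tA=O(t)$. Hence $\phi$ has finite area, and its singularities are removable.
\end{proof}

\subsection{The other lamination is straight}
Let $p$ be a linear saddle and let $\Phi$ be given by Theorem \ref{poincare}. Its indeterminacy set $I$ is discrete and does not meet the axes. The currents $\Phi^*T^\pm$ extend across $I$ to closed positive currents on $\C^2$.

\begin{pro}\label{product}
We have $\Phi^*T^+=\pr_1^*m^+$, where $m^+:=(\psi^u)^*T^+$. The measure $m^+$ has no atoms, and its support contains $0$.
\end{pro}
\begin{proof}
The measure $(\psi^s)^*T^+$ gives $\D(|\si|r)$ exactly $d$ times the mass of $\D(r)$, so it is zero. Similarly $(\psi^u)^*T^-=0$. If $m^+$ were zero, Lemma \ref{finitemass} would put $\psi^u(\C)$ in an algebraic curve. This is impossible, since the curves $U_{\si^n\eta}$ provide infinitely many disjoint graphs near $p$. So $m^+\ne0$, and $0\in\supp m^+$ by homogeneity. There are no atoms because the potentials are continuous.

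Write $\Phi^*T^+=dd^cu$ with $u$ plurisubharmonic on $\C^2$. The function $u(0,\cdot)$ is harmonic. Put
$$N(R,y):=\int_0^1u(Re^{2\pi it},y)\,dt-u(0,y).$$
Then $N(|x|,y)$ is plurisubharmonic, and $N$ is nondecreasing in $R$. As $u\circ L-d\,u$ is pluriharmonic,
\begin{equation}\label{homog}
N(|\la|R,\si y)=d\,N(R,y).
\end{equation}
The Hartogs domain $\{N(|x|,y)<1\}$ is pseudoconvex. So it has the form $\{|x|<e^{-W(y)}\}$ with $W$ subharmonic on $\C$, and $W(0)>-\infty$ because $m^+\ne0$. We show that $W$ is constant.

Since $N(1,\cdot)$ is bounded above on $\D$, \eqref{homog} gives $W(\si^{-n}y)\le n\log|\la|$ for $y\in\D$ and large $n$. Thus $W\le M\log^+|y|+O(1)$ for some $M$.

Let $\ep>0$. Apply Lemma \ref{horseshoe} with $\delta$ so small that $T^+$ has uniformly bounded potentials on balls of radius $2\delta$. Replace $K$ by a non-polar compact subset that avoids the countable set $\pr_2(I)$. For $y\in K$, the curve $\Phi(\cdot,y)$ is a limit of curves $U_\eta$ to which the lemma applies. Since $T^+=d^n(f^{-n})^*T^+$, we get
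$$N(c|\la|^{(1-\ep)n},y)=O(d^n)\qquad\text{uniformly for }y\in K.$$
By \eqref{homog}, $W(\si^{-n}y)\le\ep n\log|\la|+O(1)$ on $K$. Let $g_K$ be the Green function of $K$. The Bernstein--Walsh inequality gives
$$W(\si^{-n}y)\le\ep n\log|\la|+O(1)+Mg_K(y)\qquad(y\in\C).$$
Take $|y|\le1$. As $\ep$ is arbitrary, we find $W(y)\le o(\log|y|)$ at infinity. So $W$ is constant.

Consequently $N(R,\cdot)$ is bounded for small $R$, hence for all $R$ by \eqref{homog}. Being subharmonic, it is constant. The positive measure $u_{y\bar y}$ therefore has zero average under rotations in $x$, so it vanishes. By positivity $u_{x\bar y}=0$. Thus the closed current $dd^cu$ is the pullback of a measure on the $x$-line, and restriction to $\{y=0\}$ identifies this measure with $m^+$.
\end{proof}

Let $z=\psi^u(\xi)=\psi^s(\eta)$ be a homoclinic point. By Theorem \ref{poincare}(ii), there is a germ of biholomorphism $\tau_z$ with
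$$\tau_z(0,\eta)=(\xi,0),\qquad\Phi\circ\tau_z=\Phi.$$
We call it the \emph{transition map} of $z$.

\begin{pro}\label{affine}
Each $\tau_z$ is an affine map with diagonal linear part.
\end{pro}
\begin{proof}
By transversality, for large $n$ there is $\eta_n\ne\eta$, tending to $\eta$, such that $\tau_z(0,\eta_n)$ lies on the line $y=\si^n\eta$. Then $\psi^s(\eta_n)=z_n(\eta,\xi)$, so $\eta_n\in\sE^s$. Both $\Phi(\cdot,\eta_n)$ and $\Phi(\cdot,\si^n\eta)$ are affine reparametrizations of the injective curve $\psi^u$. Hence $\tau_z$ maps the line $y=\eta_n$ affinely to the line $y=\si^n\eta$. By the identity theorem,
$$\tau_z(x,y)=(\alpha(y)x+\beta(y),\,h(y)).$$

In the coordinates given by $\Phi$, we have $\vartheta^u=dy$ along $y=0$. So $\vartheta^u=h'(\eta)\,dy$ along $y=\eta$ near $(0,\eta)$. By equivariance, the same formula holds along $y=\si^n\eta$ near $x=\xi$. Therefore
$$c^s(z_n(\eta,\xi))=h'(\eta)h'(\eta_n).$$
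This is independent of $n$ for large $n$. So $h'$ is constant and $h$ is affine.

Finally, $\tau_z$ preserves the current $\pr_1^*m^+$, whose product with $dx$ is zero. So its product with the differential of $\alpha(y)x+\beta(y)$ is zero too. Hence $\alpha'(y)x+\beta'(y)$ vanishes whenever $x\in\supp m^+$ is near $0$. There are infinitely many such $x$, so $\alpha$ and $\beta$ are constant.
\end{proof}

It follows that $\Phi\circ\tau_z=\Phi$ on all of $\C^2$, and that $\Phi(\xi,t)=S_\xi(t)$ for $\xi\in\sE^u$. So Proposition \ref{product} also applies to $f^{-1}$, with the coordinates exchanged:
$$\Phi^*T^-=\pr_2^*m^-,\qquad m^-:=(\psi^s)^*T^-\ne0.$$

\subsection{The group of periods}
\begin{proof}[Proof of Theorem \ref{criterion}]
Let $\Gamma$ be the group of translations of $\C^2$ that leave $\Phi$ invariant. It is discrete because $\Phi$ is injective near $0$, and $L\Gamma=\Gamma$. Its real span $V$ is $L$-invariant. So $V=V_1\times V_2$ for real subspaces $V_1,V_2$ of $\C$.

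For every homoclinic point $z$, the commutator $L\tau_zL^{-1}\tau_z^{-1}$ leaves $\Phi$ invariant. It is the translation by $(L-\mathrm{id})\tau_z(0)$. Hence $\tau_z(0)\in V$. The first coordinate of $\tau_z(0)$ is $\xi$, and the second is a nonzero multiple of $\eta$. So $V_1$ and $V_2$ are nonzero, and
\begin{equation}\label{inV}
\sE^u\subset V_1.
\end{equation}
The group $\pr_1(\Gamma)$ spans $V_1$ and is stable under $\la^{-1}$, so it is dense in $V_1$. Thus $m^+$ is invariant under translation by $V_1$. Likewise $m^-$ is invariant under $V_2$. We regard $\Phi$ as a meromorphic map on $M:=\C^2/\Gamma$, and we rescale the coordinates so that each $V_i$ is $\R$ or $\C$.

\medskip
\emph{Rank $4$.} Here $m^\pm$ are nonzero multiples of Lebesgue measure. Near $p$, the measure $\mu_f$ is the image of $m^+\otimes m^-$ under $\Phi$, so it is not singular. By Theorem \ref{CD}, $(X,f)$ is a Kummer example. It remains to exclude the other ranks.

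\medskip
\emph{Rank $3$.} By symmetry, assume $V=\R\times\C$. The eigenvalues $\la,\si,\bar\si$ of $L$ on $\Gamma\simeq\Z^3$ lie off the unit circle, and $\det L|_\Gamma=\pm1$. So $L$ acts on $H^2(M,\Q)=\bigwedge^2(\Gamma\otimes\Q)^*$ with three eigenvalues off the unit circle. Its characteristic polynomial there is an integral cubic with constant term $\pm1$ and no root $\pm1$, hence irreducible.

Removing a discrete set from $M$ does not change $H^2$. So there is an equivariant map $\Phi^*:H^2(X,\Q)\to H^2(M,\Q)$, which must be zero or surjective. It is not surjective, since $f^*$ has only two eigenvalues off the unit circle. It is not zero either. Indeed, let $\omega$ be a K\"ahler form and choose a small $t$ such that the $3$-torus $Y_t:=\{\operatorname{Im}x=t\}/\Gamma$ avoids the indeterminacy set. The form $\Phi^*\omega$ is nonnegative on vertical lines and positive near the origin. So $\int_{Y_t}\Phi^*\omega\wedge d\operatorname{Re}x\ne0$, and $\Phi^*\omega$ is not exact. This is a contradiction.

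\medskip
\emph{Rank $2$.} Here $V=\R^2$, and $\la,\si$ are conjugate real quadratic units. Consider the part of the graph of $\Phi$ lying over the torus $V/\Gamma$. It is a compact real analytic set of dimension $2$. So its projection $Z\subset X$ is compact and has finite two-dimensional Hausdorff measure. By \eqref{inV}, $Z$ contains all homoclinic points. By hypothesis it therefore contains $\supp\mu_f$.

Write $\supp m^+=\R+iA$, where $A\subset\R$ is invariant under multiplication by $\la^{\pm1}$. If $A\ne\{0\}$, then $A$ accumulates at $0$. In that case $\supp(m^+\otimes m^-)$ contains, near the origin, infinitely many disjoint squares of a fixed size. Their images lie in $Z$, which is impossible. So $A=\{0\}$, and the same argument applies to $m^-$. Hence $m^\pm$ is $c_\pm$ times length on $\R$, with $c_\pm>0$. Homogeneity gives $d=|\la|$, so $d$ is quadratic.

The plane spanned by $\Theta^+$ and $\Theta^-$ is then defined over $\Q$. Consequently
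$$\Delta:=\{(\Theta^+\cdot C,\ \Theta^-\cdot C):C\in H^2(X,\Z)\}$$
is a discrete subgroup of $\R^2$.

Let $(\alpha,\beta)\in\Gamma\setminus\{0\}$; both coordinates are nonzero. Choose $v\in\C^2\setminus I$ with $\Phi(v)\notin E$, and consider the curve
$$\phi:\C/\Z\to X,\qquad\zeta\mapsto\Phi(v+\zeta(\alpha,\beta)).$$
The masses of $\phi^*T^+$ and $\phi^*T^-$ are $c_+|\alpha|$ and $c_-|\beta|$. By Lemma \ref{finitemass}, $\phi$ extends to $\mathbb P^1$. The added points carry no mass, since the potentials are continuous. Taking $C=\phi_*[\mathbb P^1]$, we get
$$(c_+|\alpha|,\,c_-|\beta|)\in\Delta.$$

The points of $\Gamma$ in any one open quadrant generate $\Gamma$. Using two adjacent quadrants, we see that $\Delta$ contains both $(c_+\alpha,c_-\beta)$ and $(c_+\alpha,-c_-\beta)$ for every $(\alpha,\beta)\in\Gamma$. So it contains $2c_+\pr_1(\Gamma)\times\{0\}$, which is not discrete. This contradiction finishes the proof.
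\end{proof}

\section{Proof of Milnor's conjecture for surface automorphisms}\label{secmain}
\subsection{Adjoint periodic points}
\begin{lem}\label{katok}
Every open set $\Omega$ meeting $\supp\mu_f$ contains a saddle periodic point $p$ such that the transverse intersections of $W^u(p)$ and $W^s(p)$ accumulate at every point of $\supp\mu_f$.
\end{lem}
\begin{proof}
Take a compact piece $P\subset\Omega$ of a Pesin block, with positive measure and small diameter. By Katok's closing lemma \cite{Ka}, almost every point of $P$ is a limit of saddle points in $\Omega$ whose local invariant manifolds have uniform size and cross each other transversally. Let $p$ be one of them, and let $\mathcal H$ be the closure of its set of homoclinic points. By the inclination lemma, $\mathcal H$ contains the other saddles, so $\mu_f(\mathcal H)>0$. As $\mathcal H$ is invariant under an iterate of $f$ and $\mu_f$ is mixing, $\mathcal H$ has full measure.
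\end{proof}

Assume now that $p$ is fixed, and let $\eta\in\sE^s$ and $\xi\in\sE^u$. There is a horseshoe $\Lambda$ containing $p$ and the orbits of $\psi^s(\eta)$ and $\psi^u(\xi)$. For large $n,m$, it contains a cycle $q_{n,m}$ with the following itinerary. It follows the first homoclinic orbit up to $\psi^s(\eta)$, takes $n$ steps to come near $\psi^u(\xi)$, follows the second homoclinic orbit, and closes up after $m$ further steps near $p$. It has a period of the form $n+m+k_0$, with $k_0$ fixed.

These cycles are a two-parameter version of the adjoint sequences of \cite{JX}. Let $V(n,m)$ be the unstable eigenvalue of $Df^{n+m+k_0}$ along $q_{n,m}$, divided by $\la^{n+m+k_0}$.

\begin{lem}\label{distortion}
There is $\delta<1$ such that, uniformly in $n$ and $m$,
$$\frac{V(n+1,m)}{V(n,m)}=1+O(\delta^n),\qquad\frac{V(n,m+1)}{V(n,m)}=1+O(\delta^m).$$
Moreover $\lim_{m\to\infty}V(n,m)=c^u(z_n(\eta,\xi))$.
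\end{lem}
\begin{proof}
Since $\Lambda$ is totally disconnected, its unstable bundle has a nonvanishing H\"older section $e$ with $e(p)=(\psi^u)'(0)$. Write $Df\,e=\la J\cdot e\circ f$. Then $J$ is H\"older, $J(p)=1$, and $V(n,m)$ is the product of $J$ along $q_{n,m}$.

The itinerary of $q_{n+1,m}$ is obtained from that of $q_{n,m}$ by inserting one step in the middle of a stay of length about $n$ near $p$. For some $\delta_0<1$, the inserted point is $O(\delta_0^{n/2})$-close to $p$. Corresponding points of the two cycles, at cyclic distance $i$ from the insertion, are $O(\delta_0^{n/2+i})$-close. Summing over $i$ gives the first estimate. The second is symmetric.

In the same way, $V(n,m)$ converges as $m\to\infty$ to $\prod_{i\in\Z}J(f^iz)$, where $z=z_n(\eta,\xi)$. Write $z=\psi^u(\xi')$. We have
$$\vartheta^s\big(Df^{2i}(\psi^u)'(\la^{-i}\xi')\big)=\la^{2i}c^u(z).$$
As $i\to\infty$, both $(\psi^u)'(\la^{-i}\xi')$ and $e(f^{-i}z)$ tend to $e(p)$, and $\vartheta^s(e(f^iz))\to1$. So the infinite product equals $c^u(z)$.
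\end{proof}

\subsection{Finitely generated multipliers imply linearity}
Let $h$ be the absolute logarithmic height. We use the following consequence of Baker's theorem on linear forms in logarithms; see \cite[Chapters 3--4]{EG}.

\begin{thm}\label{baker}
Let $G\subset\C^*$ be a finitely generated group of algebraic numbers. There is $C>0$ such that $|\alpha-1|\ge(2+h(\alpha))^{-C}$ for all $\alpha\in G\setminus\{1\}$.
\end{thm}

\begin{pro}\label{arithmetic}
Let $p$ be a saddle fixed point with a homoclinic point. If the multipliers of the saddle cycles meeting some neighborhood of $p$ lie in a finitely generated field, then $p$ is linear.
\end{pro}
\begin{proof}
Choose a finitely generated ring $R\subset\C$, smooth over $\Z$, whose fraction field contains these multipliers. We may assume that $X$ has a smooth projective model over $R$ on which $f$ is an automorphism. The group $R^*$ is finitely generated \cite[Chapter 2, \S7]{La}.

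A saddle point of period $k$ is an isolated fixed point of $f^k$, so it is algebraic over the fraction field of $R$. By properness, it extends over every valuation ring $\mathcal O\supset R$ of the algebraic closure of that field. Then $Df^k$ is given by an element of $\mathrm{GL}_2(\mathcal O)$, whose eigenvalues are units. Hence the multipliers and their inverses are integral over $R$. Since $R$ is normal, we get $V(n,m)\in R^*$ for large $n,m$.

We next specialize. The inclusion $R\subset\C$ is a point $t_0$ of the complex manifold $(\operatorname{Spec}R)(\C)$. Let $B$ be a small ball around $t_0$ over which the horseshoe $\Lambda$ persists, and let $V_t(n,m)$ be the analogue of $V(n,m)$ for the automorphism $f_t$. Then $V_t(n,m)$ is the value at $t$ of the element $V(n,m)\in R$. Indeed, the cycle is defined on a cover of $\operatorname{Spec}R$ which is \'etale at $t_0$, because $t_0$ lies over the generic point. So the two holomorphic functions agree near $t_0$, and hence on $B$.

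Algebraic points are dense in $B$. If $\alpha\in R^*$ has infinite order, then so does $\alpha(t)$ for some algebraic $t\in B$: either $\alpha$ is constant on $B$, or $|\alpha(t)|\ne1$ on a nonempty open subset. Roots of unity are constant on $B$. By induction on the rank of the kernel, there are algebraic points $t_1,\dots,t_r\in B$ such that evaluation at these points is injective on $R^*$.

Fix $t=t_i$. The numbers $V_t(n,m)$ lie in the image of $R^*$, a finitely generated group of algebraic numbers. At each place $v$ of the field of definition, the norm of $Df_t$ is bounded on the projective variety $X_t$ by a constant $C_v$, and $C_v=1$ for almost all $v$. So the multipliers of a cycle of period $k$ have height $O(k)$. This gives $h(V_t(n,m))=O(n+m)$.

Compare Theorem \ref{baker} with Lemma \ref{distortion}, applied to $f_t$. For large $n$ and all $m\ge n$, we obtain
$$V_t(n,m+1)=V_t(n,m),\qquad V_t(n+1,n+1)=V_t(n,n+1).$$
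These identities hold at $t_1,\dots,t_r$, so they hold in $R$. By the last assertion of Lemma \ref{distortion},
$$c^u(z_{n+1}(\eta,\xi))=V(n+1,n+1)=V(n,n+1)=c^u(z_n(\eta,\xi)).$$
The same argument for $f^{-1}$ treats $c^s$.
\end{proof}

\subsection{End of the proofs}
A proper invariant algebraic subset of $X$ contains only finitely many saddle points. This is because an automorphism of a compact Riemann surface has at most two periodic points whose multiplier has modulus different from $1$.

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). Outside a proper invariant algebraic subset of $X$, the map $\pi$ is an isomorphism and $\epsilon$ is \'etale over its image. A cycle of period $n$ outside this subset lifts to a cycle of $\hat f$ of period $nk$, with $k\le\deg\epsilon$. So its multipliers have the form $\zeta\alpha^n$, where $\zeta^k=1$ and $\alpha$ is an eigenvalue of the linear part of $\hat f$. These eigenvalues are algebraic, since the linear part preserves a lattice. This proves (ii).

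Clearly (ii) implies (iii). Assume (iii), and choose $p\in\Omega$ by Lemma \ref{katok}. Let $g$ be an iterate of $f$ fixing $p$. By Proposition \ref{arithmetic}, $p$ is a linear saddle of $g$. By Theorem \ref{criterion}, $(X,g)$ is a Kummer example. Since $\mu_g=\mu_f$, Theorem \ref{CD} gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{K3}]
Suppose that $f$ multiplies a meromorphic $k$-canonical form by $c$. All but finitely many saddle cycles avoid the divisor of this form, and for those of period $n$ we have $(\la^u\la^s)^k=c^n$. If the unstable multipliers lay in a finitely generated field, then so would all the multipliers, contradicting Theorem \ref{main}. For the last assertion, a K3 surface has a holomorphic $2$-form which is unique up to a scalar, and a projective K3 surface carrying a Kummer example of positive entropy has Picard number at least $17$ \cite[Classification Theorem]{CDup}.
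\end{proof}

\end{document}
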